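\documentclass[reqno]{amsart}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\id}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[KPZ universality in a random environment]{KPZ Universality for the Stochastic Six Vertex Model in a Random Environment}
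\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stochastic six vertex model with i.i.d.\ random vertex weights converges to the directed landscape and to the KPZ fixed point, for almost every realization of the weights. The disorder and the asymmetry are both fixed, and neither needs to be small. The proof combines Markov duality with a hypercontractive estimate on mesoscopic boxes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stochastic six vertex model}
The stochastic six vertex (S6V) model of Gwa and Spohn \cite{GS92} is a random family of up-right lines on $\ZZ^2$, with at most one line on each edge. A vertex that receives zero or two lines emits the same number. A lone line reaching the vertex $v$ from the south goes straight with probability $b_1(v)$ and otherwise turns east. A lone line reaching $v$ from the west goes straight with probability $b_2(v)$ and otherwise turns north.

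For constant weights the fluctuations are well understood. \cite{BCG16} proves the GUE Tracy--Widom limit for step initial data. \cite{ACH24a, ACH24b} prove convergence to the directed landscape \cite{DOV22} and to the KPZ fixed point \cite{MQR21}. Under weak asymmetry, \cite{CGST20} derives the KPZ equation with the help of the Markov duality proved in \cite{Lin19}. Exact formulas survive when $b_1/b_2$ is constant and $(1-b_1)/(1-b_2)$ is a function of the row times a function of the column \cite{BP18}. Universality predicts that no such structure is needed, but much less is known without it. For periodic weights, \cite{DL23} proves a law of large numbers.

In this paper we choose the weights independently at every vertex, fix them, and find the full scaling limit of the resulting model. Throughout, the pairs $\omega_v=(b_1(v),b_2(v))\in[0,1]^2$, $v\in\ZZ^2$, are i.i.d., their means are $\bar b_1,\bar b_2$, and
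\begin{equation}\label{eq:assumption}
\PP\big(\omega_v\in(0,1)^2\big)>0,\qquad \bar b_1<\bar b_2 .
\end{equation}
The case $\bar b_1>\bar b_2$ reduces to this one by exchanging occupied and empty edges. We write
\[
q=\bar b_1/\bar b_2\in(0,1),\qquad \kappa=(1-\bar b_1)/(1-\bar b_2)>1 .
\]

Given the environment $\omega$, let $\chi^1_v,\chi^2_v$, $v\in\ZZ^2$, be independent Bernoulli variables with means $b_1(v),b_2(v)$. We call them the \emph{coins}. Their conditional law $\PP^\omega$ is the \emph{quenched} law. The joint law $\PP$ of $\omega$ and $\chi$ is the \emph{averaged} law. All initial conditions will be run with the same coins.

\begin{defin}\label{def:height}
A \emph{height function} is a map $G:\ZZ\to\ZZ$ with $G(x-1)-G(x)\in\{0,1\}$. The site $x$ is occupied if this difference is $1$. The \emph{solution} started from $G$ at time $s$ is defined by $H(\cdot,s)=G$ and, for $t>s$,
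\begin{equation}\label{eq:rule}
H(x,t)=H(x-1,t-1)+\chi^2_{(x,t)}\id_{\{(i,j)=(1,0)\}}-\chi^1_{(x,t)}\id_{\{(i,j)=(0,1)\}} .
\end{equation}
Here $i=H(x-1,t)-H(x-1,t-1)$ and $j=H(x-1,t-1)-H(x,t-1)$ count the lines entering the vertex $(x,t)$ from the west and from the south.
\end{defin}

Call $v$ a \emph{turning vertex} if $\chi^1_v=\chi^2_v=0$. At such a vertex, \eqref{eq:rule} does not involve $H(x-1,t)$. Almost surely the turning vertices of each row are unbounded in both directions, so the solution is well defined.

\begin{defin}
For $u=(x,s)$ and $w=(y,t)$ in $\ZZ^2$ with $s\le t$, let $d(u,w)$ be the value at $w$ of the solution started at time $s$ from the step $G(\cdot)=\max(x-\cdot,0)$.
\end{defin}

\subsection{KPZ universality in a fixed environment}
For the constant weights $\bar b_1,\bar b_2$, the limit shape of $d(0,(x,t))$ in the fan $\kappa^{-1}\le x/t\le\kappa$ is
\[
\varphi(x,t)=\frac{(\sqrt{\kappa t}-\sqrt x)^2}{\kappa-1}.
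\]
Fix a direction $\mu\in(\kappa^{-1},\kappa)$, and let $\Lambda(x,t)=Jt-\rho x$ be the tangent plane of $\varphi$ at $(\mu,1)$. The constants that we need are
\[
\rho=\frac{\sqrt{\kappa/\mu}-1}{\kappa-1},\quad
J=\frac{\kappa-\sqrt{\kappa\mu}}{\kappa-1},\quad
\alpha=\Big(\frac{\kappa}{\mu}\Big)^{\frac16}\frac{(\sqrt\kappa-\sqrt\mu)^{\frac23}(\sqrt{\kappa\mu}-1)^{\frac23}}{\kappa-1},\quad
\beta=\frac{2\alpha^2}{\rho(1-\rho)} .
\]
Put $[x,t]_N=\big(\lfloor\mu tN+\beta xN^{2/3}\rfloor,\lfloor tN\rfloor\big)$, and define
\[
W(u,w)=\Lambda(w-u)-d(u,w),\qquad
\LL_N(x,s;y,t)=\frac{W([x,s]_N,[y,t]_N)}{\alpha N^{1/3}} .
\]

The directed landscape $\LL$ \cite{DOV22} is a random continuous function on $\RR^4_\uparrow=\{(x,s;y,t):s<t\}$. Its restrictions to disjoint time intervals are independent. It satisfies
\[
\LL(x,s;y,t)=\max_z\{\LL(x,s;z,r)+\LL(z,r;y,t)\},\qquad s<r<t,
\]
and for each $\theta>0$ the field $\theta^{-1/3}\LL(\theta^{2/3}x,\theta s;\theta^{2/3}y,\theta t)$ has the law of $\LL$. We say that random functions \emph{converge in law locally uniformly} if their restrictions to each compact set converge weakly in the supremum norm.

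\begin{theorem}\label{thm:main}
Assume \eqref{eq:assumption} and fix $\mu\in(\kappa^{-1},\kappa)$. For almost every environment $\omega$, under $\PP^\omega$, the field $\LL_N$ converges in law locally uniformly on $\RR^4_\uparrow$ to the directed landscape as $N\to\infty$. In particular, for almost every $\omega$ and all $z\in\RR$,
\[
\lim_{N\to\infty}\PP^\omega\bigg(\frac{\varphi(\mu,1)N-d\big(0,(\lfloor\mu N\rfloor,N)\big)}{\alpha N^{1/3}}\le z\bigg)=F_{\mathrm{GUE}}(z).
\]
\end{theorem}

For general initial data, let $H_N$ be the solution started at time $0$ from a deterministic height function $G_N$, and set
\[
\hh_N(x,t)=\frac{(\Lambda-H_N)([x,t]_N)}{\alpha N^{1/3}},\qquad f_N=\hh_N(\cdot,0).
\]
Recall that $f_N\to f$ \emph{in the hypograph sense} if $\limsup f_N(y_N)\le f(y)$ whenever $y_N\to y$, and every $y$ is the limit of some sequence $y_N$ with $f_N(y_N)\to f(y)$.

\begin{theorem}\label{thm:fixedpoint}
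In the setting of Theorem \ref{thm:main}, suppose that $f_N(y)\le A_0(1+|y|)$ for a constant $A_0$, and that $f_N\to f\not\equiv-\infty$ in the hypograph sense. For almost every $\omega$, under $\PP^\omega$, the function $\hh_N$ converges in law locally uniformly on $\RR\times(0,\infty)$, jointly with $\LL_N$, to the KPZ fixed point
\[
\hh(x,t)=\sup_{y\in\RR}\{f(y)+\LL(y,0;x,t)\}.
\]
\end{theorem}

\begin{remark}
The ratio $b_1(v)/b_2(v)$ may vary from vertex to vertex, and even the sign of the local bias may change. In general, therefore, the model with a fixed $\omega$ has no known Yang--Baxter structure or explicit stationary measure. As far as we know, no limit law for its fluctuations was available before.
\end{remark}

\begin{remark}
Under $\PP$, each solution is an S6V model with the constant weights $\bar b_1,\bar b_2$. We use the known results for that model to identify the limit. The content of the theorems is that fixing $\omega$ does not change this limit, which is not automatic. If all weights lie in $\{0,1\}$, the averaged model is unchanged, while $\PP^\omega$ is a point mass. The first condition in \eqref{eq:assumption} says that any positive density of nondegenerate vertices is enough. Our argument does not treat a prescribed deterministic array of weights, such as a periodic one.
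\end{remark}

\begin{remark}
By Fubini's theorem, Theorem \ref{thm:fixedpoint} extends to random initial data independent of $(\omega,\chi)$, provided that they can be coupled so that its hypotheses hold almost surely. Bernoulli data of density $\rho$ are an example.
\end{remark}

The mechanism behind the theorems is noise sensitivity, in the sense of \cite{BKS99}. The environment is a noisy observation of the coins, and we show that it says almost nothing about the height on the scale $N^{1/3}$. The closest earlier work is \cite{HP24}, which proves that the directed landscape is a black noise and deduces that it decouples from the microscopic driving noise. That result suggests convergence in probability with respect to $\omega$, but it gives no rate for the discrete model, which an almost sure statement requires. Noise sensitivity of last passage percolation is proved in \cite{AHT26}.

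The S6V model has no geodesics, and its height is not monotone in the coins. We therefore work with the influences of mesoscopic boxes instead of single vertices. Duality gives a variational formula with a logarithmic error. This error is too large to be paid once for each box, but we can afford it once for each horizontal strip.

Several ideas are borrowed. Cutting time into strips is as in \cite{HP24}. The use of hypercontractivity follows \cite{Tal94, BKS99}, and averaging over translations comes from \cite{BKS03}. Passing from an averaged limit to a quenched one, by a variance bound along a geometric sequence, is the method of \cite{BS02} for random walks in random environments. Approximate monotonicity and bounds on the labels of second class particles, which are close relatives of Lemmas \ref{lem:duality} and \ref{lem:variational}, appear in \cite{BS10, ACH24a, DH24, DH26}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

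The positive constants $c,C$ may change from line to line and never depend on the scale. For $u\in\ZZ^2$ we write $u=(x(u),t(u))$ and $\xi(u)=x(u)-\mu t(u)$. We use the following consequences of \eqref{eq:rule}.
\begin{itemize}
\item The value $H(w)$ does not depend on the initial data to the right of $x(w)$.
\item If the occupied sites of one solution are contained in those of another, the same inclusion holds for all later edges.
\item If $x(u)\le x(w)$, then $d(u,w)$ counts the lines leaving the rectangle $(x(u),x(w)]\times(t(u),t(w)]$ through its right side, when its left side is full and its bottom is empty. It depends only on the coins in this rectangle.
\item Moving $u$ by one lattice step adds or removes one line. Hence $d$ is $1$-Lipschitz in each of its four coordinates. If $w-u=(x,t)$, then
\begin{equation}\label{eq:trivial}
\max(0,t-x)\le d(u,w)\le t+\max(0,-x).
\end{equation}
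\end{itemize}
Under $\PP$ the pairs $\chi_v=(\chi^1_v,\chi^2_v)$ are i.i.d., and by \eqref{eq:assumption} their law charges all of $\{0,1\}^2$. The two coins at one vertex may be correlated.

The proof has four steps. The first two concern the averaged model. The third contains the main estimate, and the fourth transfers the limit to a fixed environment.

\bigskip
\noindent\textbf{Step 1: Duality and a variational formula.}
We need the one-particle case of the duality of \cite{Sch97, Lin19}, for an arbitrary order of updates.

\begin{lemma}\label{lem:duality}
Let the finite word $\zeta$ consist initially of $h$ zeros followed by ones. Perform any deterministic finite sequence of independent updates of adjacent letters, where $10$ becomes $01$ with probability $\bar b_2$, and $01$ becomes $10$ with probability $\bar b_1$. Write $\mathsf N_i=\zeta_1+\dots+\zeta_i$. Then the final word satisfies $\PP(\mathsf N_h\ge k)\le q^k/(1-q)$ for all integers $k\ge1$.
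\end{lemma}

\begin{proof}
Consider the duality functional $Y_i=\zeta_iq^{-\mathsf N_i}$. An update of the letters $i,i+1$ changes only $Y_i$ and $Y_{i+1}$. Checking the four possible pairs and using $\bar b_1=q\bar b_2$, we find that their new conditional means are
\[
(1-\bar b_2)Y_i+\bar b_1Y_{i+1}\qquad\text{and}\qquad \bar b_2Y_i+(1-\bar b_1)Y_{i+1}.
\]
This linear map has nonnegative coefficients and fixes the vector $(q^{h-i})_i$. Initially $Y_i=q^{h-i}\id_{\{i>h\}}$, so $\EE Y_i\le q^{h-i}$ at all times. The sum $\sum_{i\le h}Y_i=\sum_{j=1}^{\mathsf N_h}q^{-j}$ thus has mean at most $1/(1-q)$, and Markov's inequality applies.
\end{proof}

Given a height function $G$, a time $s$ and integers $a\le b$, let $H^{[a,b]}$ be the solution whose initial data at time $s$ agree with $G$ on $[a,b]$, with all sites $x\le a$ occupied and all sites $x>b$ empty. In particular, $H^{[x,x]}(w)=G(x)+d((x,s),w)$.

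\begin{lemma}\label{lem:variational}
If $t(w)\ge s$ and $x(w)\ge a$, then
\begin{equation}\label{eq:variational}
H^{[a,b]}(w)\le\min_{a\le x\le b}\{G(x)+d((x,s),w)\}.
\end{equation}
If $a<b\le x(w)$, then for each integer $k\ge1$, the two sides differ by at most $k\lceil\log_2(b-a)\rceil$ with $\PP$-probability at least $1-(b-a)q^k/(1-q)$.
\end{lemma}

\begin{proof}
Fix $x\in[a,b]$. The occupied edges of $H^{[a,x]}$, $H^{[a,b]}$ and $H^{[x,b]}$ are nested in this order. Call an edge a \emph{discrepancy} if it is occupied in the third solution but not in the first. Label it $1$ if it is occupied in $H^{[a,b]}$, and $0$ otherwise. At time $s$ the labels, read from left to right, are $h$ zeros followed by ones, where $h$ is the number of empty sites of $G$ in $(a,x]$.

Process the vertices of $(a,\max(b,x(w))]\times(s,t(w)]$ row by row, from left to right. Read the labels along the down-right path that separates the processed vertices from the others. The word can change only at a vertex that receives two discrepancies, and these are adjacent in the word. At such a vertex $H^{[x,b]}$ has two lines and $H^{[a,x]}$ has none, so neither solution uses the coins there. Given these two solutions, the coins at such vertices are therefore still independent with their original law. Hence, conditionally, the word evolves as in Lemma \ref{lem:duality}.

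Let $i$ be the number of discrepancies to the left of $w$ on the final path. At $(a,t(w))$ we have $H^{[a,x]}=H^{[a,b]}=H^{[x,b]}-h$. Consequently, $H^{[a,x]}(w)-H^{[a,b]}(w)$ is the number of ones among the first $i$ letters, and $H^{[x,b]}(w)-H^{[a,b]}(w)$ is the number of zeros after them. The first number is at most $\mathsf N_h$ if $i\le h$. The second is at most $\mathsf N_h$ if $i\ge h$. Thus
\begin{equation}\label{eq:split}
0\le\min\big(H^{[a,x]}(w),H^{[x,b]}(w)\big)-H^{[a,b]}(w)\le \mathsf N_h .
\end{equation}

The first inequality, used twice, gives $H^{[a,b]}(w)\le H^{[a,x]}(w)\le H^{[x,x]}(w)$, which is \eqref{eq:variational}. For the second claim, bisect $[a,b]$ repeatedly into unit intervals. This takes fewer than $b-a$ splits, in $\lceil\log_2(b-a)\rceil$ rounds. By Lemma \ref{lem:duality} and \eqref{eq:split}, each split loses more than $k$ with probability at most $q^k/(1-q)$. Finally, $H^{[x,x+1]}$ equals either $H^{[x,x]}$ or $H^{[x+1,x+1]}$.
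\end{proof}

Apply \eqref{eq:variational} at time $t(v)$ to $G=d(u,(\cdot,t(v)))$, on an interval containing $x(u),x(v),x(w)$. Then $H^{[a,b]}(w)=d(u,w)$, and we obtain
\begin{equation}\label{eq:triangle}
W(u,w)\ge W(u,v)+W(v,w),\qquad t(u)\le t(v)\le t(w).
\end{equation}

\bigskip
\noindent\textbf{Step 2: The averaged model.}
We quote two results about constant weights $0<\bar b_1<\bar b_2<1$.
\begin{itemize}
\item[(A)] \emph{Tail bounds} \cite[Section 1.3]{DH24}. For each compact interval $\II\subset(\kappa^{-1},\kappa)$ there are $c,C$ such that
\[
\PP\big(|d(0,(x,t))-\varphi(x,t)|>zt^{1/3}\big)\le Ce^{-cz},\qquad t\ge1,\quad x/t\in\II,\quad z\ge0 .
\]
\item[(B)] \emph{Airy sheet convergence} \cite{ACH24a}. For fixed $s<t$, under $\PP$, the function $\LL_N(\cdot,s;\cdot,t)$ converges in law locally uniformly on $\RR^2$ to $\LL(\cdot,s;\cdot,t)$.
\end{itemize}
The conventions of \cite{ACH24a} match ours after reflecting in the diagonal and exchanging occupied and empty edges. The correlation between $\chi^1_v$ and $\chi^2_v$ does not affect (B). Indeed, steps started at a common time are nested, so together they use at most one of the two coins at each vertex.

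For $w-u=(x,t)$, put $\psi(u,w)=\min\big((x-\mu t)^2/t,\,|x-\mu t|\big)$, read as $|x|$ when $t=0$. The function $\max(0,1-x)-\Lambda(x,1)$ is positive at $x=\kappa^{\pm1}$, and its slopes are $\rho-1<0$ and $\rho>0$. By \eqref{eq:trivial}, we can therefore fix $\II$, with $\mu$ in its interior and endpoints close to $\kappa^{\pm1}$, so that $-C\psi\le W\le-c\psi$ whenever $t=0$ or $x/t\notin\II$. For $x/t\in\II$, the difference $\varphi-\Lambda$ is comparable to $\psi$. Hence (A) gives, for all pairs $(u,w)$,
\begin{equation}\label{eq:tail}
\PP\big(-C\psi-zt^{1/3}\le W(u,w)\le-c\psi+zt^{1/3}\big)\ge1-Ce^{-cz}.
\end{equation}

Let $r\ge1$ be an integer. Call $(u,w)$ an \emph{$r$-step} if $r\le t(w)-t(u)\le2r$ and $|\xi(w)-\xi(u)|\le2r^{2/3}$. An \emph{$r$-cell} is a set of the form $\{u:t_0\le t(u)\le t_0+r,\ |\xi(u)-\xi_0|\le r^{2/3}\}$. Define the grid
\[
\Gamma_r=\big\{(x,t):t\in r\ZZ,\ x-\lfloor\mu t\rfloor\in\lfloor r^{2/3}\rfloor\ZZ\big\}.
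\]
For $u\in\ZZ^2$, let $u^+$ and $u^-$ be the points of $\Gamma_r$ at the times $r(\lfloor t(u)/r\rfloor+2)$ and $r(\lfloor t(u)/r\rfloor-1)$ whose value of $\xi$ is nearest to $\xi(u)$, with ties broken to the left. If $e=(j,0)$ and $0\le j\le r^{2/3}$, then $(u,u^++e)$ and $(u^-+e,u)$ are $r$-steps. For $t(w)-t(u)\ge5r$, inequality \eqref{eq:triangle} gives
\begin{equation}\label{eq:sandwich}
W(u^++e,w^-+e)-2\Omega\le W(u,w)\le W(u^-+e,w^++e)+2\Omega,
\end{equation}
where $\Omega$ is any upper bound for $-W$ on the four $r$-steps involved.

\begin{lemma}\label{lem:chain}
The maximum of $-W$ over the $r$-steps starting in a given $r$-cell exceeds $zr^{1/3}$ with $\PP$-probability at most $Ce^{-cz}$.
\end{lemma}

\begin{proof}
We may assume $r\ge32$. Let $j_*$ be the largest integer with $2^{j_*}\le r/16$. Given such a step $(u_0,w_0)$, define $u_j=u_{j-1}^+$ and $w_j=w_{j-1}^-$ using the grid $\Gamma_{2^j}$, for $1\le j\le j_*$. By \eqref{eq:triangle},
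\[
-W(u_0,w_0)\le-W(u_{j_*},w_{j_*})-\sum_{j=1}^{j_*}\big(W(u_{j-1},u_j)+W(w_j,w_{j-1})\big).
\]
As $(u_0,w_0)$ varies, the pair $(u_{j_*},w_{j_*})$ takes at most $C$ values, each with duration in $[r/2,2r]$ and $\psi\le Cr^{1/3}$. The pairs of index $j$ are $2^j$-steps, and take at most $C2^{5(j_*-j)/3}$ values. By \eqref{eq:tail} and a union bound, outside an event of probability $Ce^{-cz}$, every term of index $j$ is at most $(z+C(j_*-j))2^{j/3}$, and the first term is at most $zr^{1/3}$. These bounds add up to at most $C(z+1)r^{1/3}$.
\end{proof}

\begin{prop}\label{prop:averaged}
Under $\PP$, the field $\LL_N$ converges in law locally uniformly on $\RR^4_\uparrow$ to $\LL$.
\end{prop}

\begin{proof}
For the finite dimensional distributions we argue as in \cite{ACH24a}. Take finitely many points of $\RR^4_\uparrow$, and cut time at all their time coordinates. The sheets on consecutive intervals are independent, so by (B) they converge jointly. For one of the points $\mathbf p$, let $Z_N^R$ be the largest sum of these sheets along a chain joining the two ends of $\mathbf p$, with intermediate positions in $[-R,R]$. Define $Z^R$ likewise from $\LL$. Then $Z_N^R\le\LL_N(\mathbf p)$ by \eqref{eq:triangle}, and $Z^R\uparrow\LL(\mathbf p)$ as $R\to\infty$. By (B),
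\[
\lim_{R\to\infty}\lim_{N\to\infty}\EE\big[\arctan\LL_N(\mathbf p)-\arctan Z_N^R\big]=0 .
\]
So $\LL_N(\mathbf p)-Z^R_N\to0$ in probability in this double limit, and the joint convergence follows.

Next fix a compact set $K$ and a small $\epsilon>0$. Use \eqref{eq:sandwich} with $r=\lfloor\epsilon N\rfloor$ and $e=0$. The steps involved start in at most $C\epsilon^{-5/3}$ cells. By Lemma \ref{lem:chain}, we may take $\Omega=\epsilon^{1/4}N^{1/3}$ throughout $K$, outside an event of probability $C\epsilon^{-5/3}\exp(-c\epsilon^{-1/12})$. For fixed $\epsilon$, the grid points involved are bounded in number, and each is within a bounded distance of $[x,t]_N$ for some fixed $(x,t)$. The rescaled values of $W$ at these points thus converge jointly to values of $\LL$. Since $\LL$ is uniformly continuous near $K$, \eqref{eq:sandwich} shows that $\LL_N$ is asymptotically equicontinuous on $K$.
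\end{proof}

\bigskip
\noindent\textbf{Step 3: The variance of a quenched expectation.}
From now on, $n$ is a large power of $2$. Set $\gamma=10^{-4}$ and $\delta=10^{-5}$. Let $L$ and $M$ be the largest powers of $2$ with
\[
L\le n^{3/8},\qquad M\le n^{1-\gamma},
\]
and let
\[
\ell=\lfloor n^{5/8}\rfloor,\qquad \BB=\{u:|t(u)|\le n^{1+\delta},\ |\xi(u)|\le n^{2/3+\delta}\}.
\]
We write $2\BB$ for the region with both bounds doubled.

Let $\GG_n$ be the event that the following hold for all $u,w\in[-n^2,n^2]^2$ with $w-u=(x,t)$ and $t\ge0$.
\begin{itemize}
\item[(i)] $-C\psi-n^\delta t^{1/3}\le W(u,w)\le-c\psi+n^\delta t^{1/3}$, with the constants of \eqref{eq:tail}.
\item[(ii)] If $t\ge 1$ and $x/t\in\II$, then $|d(u,w)-\varphi(x,t)|\le n^\delta t^{1/3}$.
\item[(iii)] If $x\ge0$, then at each integer time in $[t(u),t(w)]$ there is a point $v$ with $x(u)\le x(v)\le x(w)$ and $W(u,w)\le W(u,v)+W(v,w)+\log^3n$.
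\end{itemize}
Then, for large $n$,
\begin{equation}\label{eq:good}
\PP(\GG_n^c)\le n^{-10}.
\end{equation}
For (i) and (ii), this follows from \eqref{eq:tail} and (A). For (iii), condition on the rows up to the given time, and apply Lemma \ref{lem:variational} on $[x(u),x(w)]$ with $k=\lceil\log^{3/2}n\rceil$.

Let $\tau_j$ be the shift $(\tau_j\chi)_v=\chi_{v+(j,0)}$. It preserves the law of $\chi$ under $\PP$, and $W(u,w)\circ\tau_j=W(u+(j,0),w+(j,0))$.

\begin{prop}\label{prop:variance}
There is $c_0>0$ such that the following holds for each $\Theta>0$ and all large $n$. Let $(u_k,w_k)$, $1\le k\le m$, be pairs of points of $\Gamma_M\cap2\BB$ with $t(u_k)<t(w_k)$, where $m\le n^{1/1000}$. Let $F:\RR^m\to[0,1]$ be $\Theta n^{-1/3}$-Lipschitz for the supremum norm. Put $\vec W=(W(u_k,w_k))_{k\le m}$ and
\[
f=\frac1\ell\sum_{j=1}^{\ell}F(\vec W\circ\tau_j).
\]
Then $\Var(\EE^\omega f)\le n^{-c_0}$.
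\end{prop}

\begin{proof}
All norms are taken under $\PP$. The function $f$ depends on finitely many of the independent variables $\chi_v$. Let $f=\sum_Sf_S$ be its Efron--Stein decomposition: $f_S$ depends only on $(\chi_v)_{v\in S}$ and has mean zero in each of these variables. Define
\[
Q(z)=\sum_{S\neq\emptyset}z^{|S|}\|f_S\|_2^2 .
\]

\smallskip
\noindent\emph{Reduction to a noise operator.}
Let $\sigma$ be the maximum of $\|\EE^\omega g(\chi_0)\|_2^2$ over the functions $g$ on $\{0,1\}^2$ with mean $0$ and norm $1$. If $\sigma=1$, a maximizer $g(\chi_0)$ is almost surely constant under $\PP^\omega$. With positive probability, $\PP^\omega$ charges all four values of $\chi_0$. So $g$ would be constant, which is impossible. Thus $\sigma<1$.

The map $g\mapsto\EE^\omega g$ is a tensor product over the vertices. Hence the variables $\EE^\omega f_S$ are orthogonal, and $\|\EE^\omega f_S\|_2^2\le\sigma^{|S|}\|f_S\|_2^2$. This gives $\Var(\EE^\omega f)\le Q(\sigma)$.

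Take $p=24/23$. By hypercontractivity on products of a finite probability space \cite[Chapter 10]{OD14}, there is $\lambda\in(0,1)$, depending only on the law of $\chi_0$, such that $Tg=\sum_S\lambda^{|S|}g_S$ satisfies $\|Tg\|_2\le\|g\|_p$ for all $g$. Choose $\vartheta\in(0,1]$ with $\sigma\le\lambda^{2\vartheta}$. Since $Q(1)\le1$, H\"older's inequality gives $Q(\sigma)\le Q(\lambda^2)^\vartheta$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
Q(\lambda^2)\le n^{-1/60}.
\end{equation}

For a set $B$ of vertices, let $D_Bg=\sum_{S\cap B\ne\emptyset}g_S$. This is $g$ minus its average over the coins in $B$. By orthogonality,
\begin{equation}\label{eq:subadd}
\|TD_{\bigcup_iB_i}g\|_2^2\le\sum_i\|TD_{B_i}g\|_2^2 .
\end{equation}
In particular, $Q(\lambda^2)\le\sum_I\|TD_If\|_2^2$, where $I$ runs over the strips $\ZZ\times(r,r+L]$ with $r\in L\ZZ$. At most $Cn^{1+\delta}/L$ strips contribute. We fix one of them.

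\smallskip
\noindent\emph{An exact maximum across the strip.}
As $L$ divides $M$, the interval $(r,r+L]$ is either disjoint from $(t(u_k),t(w_k)]$ or contained in it. In the first case, set $V_k=W(u_k,w_k)$, which does not depend on the coins in $I$. In the second case, set
\begin{equation}\label{eq:V}
V_k=\max_{a,b}\Big\{W\big(u_k,(a,r)\big)+\widehat W(a,b)+W\big((b,r+L),w_k\big)\Big\}.
\end{equation}
The maximum is over integers $x(u_k)\le a\le b\le x(w_k)$ with $(b-a)/L\in\II$. Such integers exist, because $x(w_k)-x(u_k)\ge\mu M/2$. The variable $\widehat W(a,b)$ is the number nearest to $W((a,r),(b,r+L))$ in the closed interval with center $(\Lambda-\varphi)(b-a,L)$ and radius $n^\delta L^{1/3}$.

We claim that on $\GG_n$,
\begin{equation}\label{eq:VW}
0\le W(u_k,w_k)-V_k\le2\log^3n .
\end{equation}
By (ii), the truncation defining $\widehat W$ has no effect, so the first inequality is \eqref{eq:triangle}. For the second, apply (iii) twice. This gives $x(u_k)\le a\le b\le x(w_k)$ for which the three values of $W$ along the chain $u_k,(a,r),(b,r+L),w_k$ add up to at least $W(u_k,w_k)-2\log^3n$. We must check that $(b-a)/L\in\II$. Since $\psi(u_k,w_k)\le Cn^{1/3+2\delta+\gamma}$, property (i) gives $W(u_k,w_k)\ge-n^{0.34}$. It also bounds the first and third values from above by $n^{0.34}$. So the middle value is at least $-4n^{0.34}$. If $(b-a)/L\notin\II$, the middle pair has $\psi\ge cL$, and (i) makes its value at most $-cn^{3/8}$. This is impossible for large $n$, and \eqref{eq:VW} follows.

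Let $g=\ell^{-1}\sum_{j=1}^\ell F(\vec V\circ\tau_j)$. By \eqref{eq:good}, \eqref{eq:VW} and shift invariance,
\begin{equation}\label{eq:fg}
\|f-g\|_2\le Cn^{-1/3}\log^3n .
\end{equation}

\smallskip
\noindent\emph{The influence of a box.}
Let $B\subset I$ be an $L\times L$ box, and obtain $\chi'$ from $\chi$ by resampling the coins in $B$ from their averaged law. In \eqref{eq:V}, only the middle term can change, and it changes by at most $2n^\delta L^{1/3}$. Therefore
\[
\big|F(\vec V(\chi))-F(\vec V(\chi'))\big|\le\Delta:=2\Theta n^{\delta-1/3}L^{1/3}.
\]
For each $k$ to which \eqref{eq:V} applies, let $(a_k,b_k)$ be the lexicographically first maximizer. Let $A_B$ be the event that some interval $(a_k,b_k]$ contains a column of $B$. If $\chi\notin A_B$, each maximizer for $\chi$ has the same value for $\chi'$, so $V_k(\chi')\ge V_k(\chi)$ for all $k$. By symmetry, $\vec V(\chi)=\vec V(\chi')$ unless $\chi$ or $\chi'$ lies in $A_B$. Applying this to each shift gives
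\[
|g(\chi)-g(\chi')|\le\Delta,\qquad \EE|g(\chi)-g(\chi')|\le2\Delta\pi_B,\qquad\text{where }\ \pi_B=\frac1\ell\sum_{j=1}^\ell\PP\big(A_{B-(j,0)}\big).
\]
By Jensen's inequality, $\|D_Bg\|_p\le\|g(\chi)-g(\chi')\|_p\le\Delta(2\pi_B)^{1/p}$.

Now partition $I$ into such boxes. An interval $(a_k,b_k]$ has length at most $\kappa L$. For fixed $B$, it meets the columns of $B-(j,0)$ for at most $CL$ values of $j$. For fixed $j$, it does so for at most $C$ boxes $B$. Hence
\[
\max_B\pi_B\le CmL/\ell,\qquad \sum_B\pi_B\le Cm .
\]
Since $2/p=1+11/12$, inequality \eqref{eq:subadd} and hypercontractivity give
\begin{equation}\label{eq:strip}
\|TD_Ig\|_2^2\le\sum_B\|D_Bg\|_p^2\le C\Delta^2m^2(L/\ell)^{11/12}.
\end{equation}

\smallskip
\noindent\emph{Summing over the strips.}
The operator $TD_I$ is a contraction on $L^2$. So \eqref{eq:fg} and \eqref{eq:strip} yield
\[
Q(\lambda^2)\le C\,\frac{n^{1+\delta}}{L}\,n^{-2/3}\Big(\log^6n+m^2n^{2\delta}L^{2/3}(L/\ell)^{11/12}\Big)
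\le Cn^{-\frac1{24}+\delta}\Big(\log^6n+n^{\frac1{500}+2\delta+\frac1{48}}\Big).
\]
For large $n$, this is at most $n^{-1/60}$. We have proved \eqref{eq:goal}.
\end{proof}

\bigskip
\noindent\textbf{Step 4: Fixing the environment.}
It remains to remove the average over shifts. For monotone functions, \eqref{eq:sandwich} does this. From now on, $u^\pm$ refer to the grid $\Gamma_M$, and
\[
W^{\mathrm{in}}(u,w)=W(u^+,w^-),\qquad W^{\mathrm{out}}(u,w)=W(u^-,w^+).
\]

\begin{prop}\label{prop:transfer}
For each large $n$, let $\mathcal P_n$ be a deterministic set of pairs $(u,w)$ of lattice points of $\BB$ with $t(w)-t(u)\ge5M$. Let $\Phi_n:\RR^{\mathcal P_n}\to[0,1]$ be nondecreasing in each coordinate and $\Theta n^{-1/3}$-Lipschitz for the supremum norm, with $\Theta$ fixed. Then for almost every $\omega$, as $n\to\infty$ along the powers of $2$,
\[
\EE\,\Phi_n(W^{\mathrm{in}})-o(1)\le\EE^\omega\Phi_n(W)\le\EE\,\Phi_n(W^{\mathrm{out}})+o(1).
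\]
\end{prop}

\begin{proof}
Let $f^{\mathrm{in}}$ and $f^{\mathrm{out}}$ be the averages of $\Phi_n(W^{\mathrm{in}}\circ\tau_j)$ and $\Phi_n(W^{\mathrm{out}}\circ\tau_j)$ over $1\le j\le\ell$. Note that $\ell\le M^{2/3}$. On $\GG_n$, property (i) lets us take $\Omega=Cn^\delta M^{1/3}$ in \eqref{eq:sandwich}. Therefore, on $\GG_n$,
\[
f^{\mathrm{in}}-Cn^{\delta-\gamma/3}\le\Phi_n(W)\le f^{\mathrm{out}}+Cn^{\delta-\gamma/3},
\]
and $\delta<\gamma/3$. By \eqref{eq:good}, the sum $\sum_n\PP^\omega(\GG_n^c)$ has finite mean, so $\PP^\omega(\GG_n^c)\to0$ almost surely.

The set $\Gamma_M\cap2\BB$ has at most $Cn^{5\gamma/3+2\delta}$ points, and hence at most $n^{1/1000}$ pairs. Proposition \ref{prop:variance} thus applies to $f^{\mathrm{in}}$ and $f^{\mathrm{out}}$. Since $n^{-c_0}$ is summable over the powers of $2$, we have $\EE^\omega f^{\mathrm{in}}-\EE f^{\mathrm{in}}\to0$ almost surely, and likewise for $f^{\mathrm{out}}$. By shift invariance, $\EE f^{\mathrm{in}}=\EE\,\Phi_n(W^{\mathrm{in}})$ and $\EE f^{\mathrm{out}}=\EE\,\Phi_n(W^{\mathrm{out}})$.
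\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a compact set $K\subset\RR^4_\uparrow$ and a dense sequence $g_1,g_2,\dots$ in $C(K)$. For a bounded function $X$ on $K$, put
\[
U_k(X)=\Big(\sup_K(X-g_i),\ \inf_K(X-g_i)\Big)_{i\le k}\in\RR^{2k}.
\]
Each coordinate is nondecreasing and $1$-Lipschitz in $X$. Let $F:\RR^{2k}\to[0,1]$ be a product of functions of single coordinates of the form $z\mapsto\min(1,\max(0,(z-a)/\epsilon))$, with rational $a$ and rational $\epsilon>0$. Then $F(U_k(\LL_n))$ is a function $\Phi_n(W)$ of the kind allowed in Proposition \ref{prop:transfer}.

Replacing $W$ by $W^{\mathrm{in}}$ or $W^{\mathrm{out}}$ moves the rescaled arguments by $o(1)$, uniformly on $K$. By Proposition \ref{prop:averaged}, both bounds in Proposition \ref{prop:transfer} converge to $\EE F(U_k(\LL))$. There are countably many choices of $k$ and $F$, and these test functions determine convergence in law on $\RR^{2k}$. So for almost every $\omega$, the vector $U_k(\LL_n)$ converges in law under $\PP^\omega$ to $U_k(\LL)$, for every $k$. In particular, the distances $\sup_K|\LL_n-g_i|$ converge jointly.

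If $O$ is open in the supremum norm, then $O\cap C(K)$ is covered by countably many open balls that are centered at the $g_i$ and contained in $O$. Taking finite unions of these balls, we obtain
\[
\liminf_n\PP^\omega(\LL_n|_K\in O)\ge\PP(\LL|_K\in O).
\]
Letting $K$ run through a countable exhaustion of $\RR^4_\uparrow$ proves the theorem along the powers of $2$.

For general $N$, write $N=\theta n$ with $n$ a power of $2$ and $\theta\in[1,2)$. Then
\[
\LL_N(x,s;y,t)=\theta^{-1/3}\LL_n(\theta^{2/3}x,\theta s;\theta^{2/3}y,\theta t).
\]
Along any subsequence on which $\theta$ converges, the right side converges in law locally uniformly to a rescaled copy of $\LL$. This copy has the law of $\LL$, which completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:fixedpoint}}

We write $\hh_N$ as a maximum over starting points, and show that distant starting points do not contribute under $\PP^\omega$. It suffices to work on one compact set $K\subset\RR\times(0,\infty)$. Put $a_N=-\lfloor N^{3/2}\rfloor$. For $(x,t)\in K$ and $w=[x,t]_N$, let
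\[
Y_N(x,t)=\big\{y\in\RR:a_N\le\lfloor\beta yN^{2/3}\rfloor\le x(w)\big\}.
\]
These intervals exhaust $\RR$ as $N\to\infty$, uniformly on $K$.

\begin{lemma}\label{lem:general}
For almost every $\omega$, with $\PP^\omega$-probability tending to $1$, all $(x,t)\in K$ satisfy
\[
\Big|\hh_N(x,t)-\sup_{y\in Y_N(x,t)}\{f_N(y)+\LL_N(y,0;x,t)\}\Big|\le N^{-1/3}\log^3N .
\]
\end{lemma}

\begin{proof}
Fix $w$ as above and write $s=t(w)\le CN$. Set $x_{s+1}=x(w)+1$. For $i=s,\dots,1$, let $x_i$ be the largest integer below $x_{i+1}$ such that $(x_i,i)$ is a turning vertex. By \eqref{eq:rule}, the coins and the heights on $[x_i-1,x(w)]$ at time $i-1$ determine the heights on $[x_i,x(w)]$ at time $i$. So $H_N(w)$ depends on $G_N$ only through its values on $[x_1-1,x(w)]$.

Under $\PP$ the differences $x_{i+1}-x_i$ are i.i.d.\ geometric variables. Hence $x_1-1\ge a_N$ outside an event of probability $e^{-N}$, for large $N$. In that case $H_N(w)=H^{[a_N,x(w)]}(w)$, with $G=G_N$. Apply Lemma \ref{lem:variational} with $k=\lceil\log^{3/2}N\rceil$, and take a union bound over $w$. The claimed bound fails with $\PP$-probability at most $N^{-10}$ for large $N$. This is summable in $N$, so the quenched probability of failure tends to $0$ almost surely.
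\end{proof}

\begin{lemma}\label{lem:decay}
Fix $A>0$. For almost every $\omega$, the positive parts of
\[
Z_N=\sup_{(x,t)\in K}\ \sup_{y\in Y_N(x,t)}\{\LL_N(y,0;x,t)+A|y|\}
\]
are tight under $\PP^\omega$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $n$ be the power of $2$ with $N\in[n,2n)$. Let $K_n$ be the set of all points $[x,t]_N$ with $(x,t)\in K$ and $N\in[n,2n)$. Write $\bar\xi(u)=\xi(u)/n^{2/3}$. It suffices to prove, for each fixed $A'>0$, that the maximum of
\begin{equation}\label{eq:penalized}
n^{-1/3}W(u,w)+A'|\bar\xi(u)|
\end{equation}
over $w\in K_n$ and $u\in[-n^2,n^2]\times\{0\}$ is tight from above under $\PP^\omega$.

If $u\notin\BB$, then $|\bar\xi(u)|>n^\delta$, so $\psi(u,w)\ge cn^{1/3+\delta}|\bar\xi(u)|$. On $\GG_n$, property (i) then makes \eqref{eq:penalized} negative for large $n$. Recall that $\PP^\omega(\GG_n)\to1$ almost surely.

Let $\Psi_n(W)$ be the maximum of \eqref{eq:penalized} over the remaining pairs, those with $u\in\BB$. It is nondecreasing and $n^{-1/3}$-Lipschitz in $W$. Apply Proposition \ref{prop:transfer} to $\min(1,\max(0,\Psi_n-z))$. Almost surely, for all integers $z$,
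\begin{equation}\label{eq:outer}
\limsup_n\PP^\omega\big(\Psi_n(W)>z+1\big)\le\limsup_n\PP\big(\Psi_n(W^{\mathrm{out}})>z\big).
\end{equation}

To bound the right side, take $r=C_1n$, where $C_1$ is a large even integer depending on $K$. Choose $w_*$ at time $3r/2$ with $|\xi(w_*)|\le1$. For each integer $|k|\le2n^\delta$, choose $v_k$ at time $-3r/2$ with $|\xi(v_k)-kn^{2/3}|\le1$. If $\lfloor\bar\xi(u)\rfloor=k$ and $w\in K_n$, then $(v_k,u^-)$ and $(w^+,w_*)$ are $r$-steps, and all the points $w^+$ lie in one $r$-cell. By \eqref{eq:triangle},
\[
W^{\mathrm{out}}(u,w)\le W(v_k,w_*)-W(v_k,u^-)-W(w^+,w_*).
\]
Apply \eqref{eq:tail} to the first term and Lemma \ref{lem:chain} to the other two. For some $c_1>0$ and every $z'\ge0$, the right side is at most $n^{1/3}(3z'-c_1k^2)$ for all such $u$ and $w$, outside an event of probability $Ce^{-cz'}$. Take $z'=z/6+c_1k^2/6$ and sum over $k$. Since $A'(|k|+1)-c_1k^2/2$ is bounded above, the right side of \eqref{eq:outer} is at most $Ce^{-cz}$ for large $z$.
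\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixedpoint}]
Fix $\omega$ for which the conclusions of Theorem \ref{thm:main}, Lemma \ref{lem:general} and Lemma \ref{lem:decay} hold, the last with $A=A_0+1$. By Skorokhod's theorem, every subsequence has a further subsequence that can be coupled so that, almost surely, $\LL_N\to\LL$ locally uniformly, $Z_N$ is bounded above, and the error in Lemma \ref{lem:general} tends to $0$.

Let $(x_N,t_N)\to(x,t)$ in $K$. For each $y$, choose $y_N\to y$ with $f_N(y_N)\to f(y)$. Lemma \ref{lem:general} then gives $\liminf\hh_N(x_N,t_N)\ge\hh(x,t)>-\infty$. On the other hand,
\[
f_N(y)+\LL_N(y,0;x_N,t_N)\le A_0+Z_N-|y|,\qquad y\in Y_N(x_N,t_N).
\]
So the maximizers in Lemma \ref{lem:general} stay bounded. Passing to their limit points and using hypograph convergence, we get $\limsup\hh_N(x_N,t_N)\le\hh(x,t)$. Thus $\hh_N(x_N,t_N)\to\hh(x,t)$ along every convergent sequence in $K$. This implies that $\hh_N\to\hh$ uniformly on $K$, and the theorem follows.
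\end{proof}

\end{document}
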